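\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\EE{\mathbb{E}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\II{\mathbf{1}}\def\eps{\varepsilon}\def\Var{\mathsf{Var}}\def\cE{\mathcal{E}}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{rem}{Remark}

\title{Exponential concentration at the scale $|v|^{d^{-1+o(1)}}$\\ for isotropic First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that in rotation invariant First Passage Percolation on $\RR^{d+1}$, the passage time from $0$ to $v$ is exponentially concentrated around $\mu|v|$ at the scale $|v|^{\alpha}$, with $\alpha=e^{C\sqrt{\log d}}/d$. Up to a factor $d^{o(1)}$, this is the order $1/d$ predicted for the Kardar--Parisi--Zhang growth exponent. The previous bound, due to Armstrong and Bou-Rabee, was an unspecified $\alpha<1/2$. The main step shows that, in high dimension, the intervals on which a geodesic can be cheaply rerouted do not form long chains.

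\medskip
\noindent{\bf Résumé}: Pour la percolation de premier passage isotrope dans $\RR^{d+1}$, on montre que le temps de passage de $0$ à $v$ se concentre exponentiellement autour de $\mu|v|$ à l'échelle $|v|^{\alpha}$, où $\alpha=e^{C\sqrt{\log d}}/d$. À un facteur $d^{o(1)}$ près, c'est l'ordre $1/d$ prédit pour l'exposant de Kardar, Parisi et Zhang.
\end{abstract}

\section{Introduction}

First Passage Percolation, which goes back to Hammersley and Welsh \cite{HW}, is the study of random metrics at large scales. We work with its rotation invariant version in $\RR^{d+1}$, so that $d$ counts the transverse dimensions. Let $\omega$ be a homogeneous Poisson process or a Gaussian white noise on $\RR^{d+1}$. Let $\zeta\geq0$ be a smooth radial function supported in the unit ball, and $\varphi$ a continuous monotone function with values in a compact subset of $(0,\infty)$. Put $\rho=\varphi(\zeta*\omega)$ and
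$$T(u,v)=\inf_{\gamma:u\to v}\int_\gamma\rho(x)\,|dx|\;,$$
the infimum being over rectifiable curves. By subadditivity and isotropy, $T(0,v)$ is equivalent to $\mu|v|$ for a constant $\mu>0$. The difference is expected to be of order $|v|^{\chi(d)}$, where $\chi(d)$ is the Kardar--Parisi--Zhang growth exponent.

The behaviour of $\chi(d)$ for large $d$ is an old question. Wolf and Kertész \cite{WK} proposed $\chi=1/(2d+1)$, and Kim and Kosterlitz \cite{KK} proposed $\chi=1/(d+2)$. Neither formula is now thought to be exact, but the order $1/d$ is supported by renormalization and numerical work \cite{CGMMP,O}. Other authors predict that $\chi$ vanishes above a finite dimension \cite{La}. All these predictions imply $\chi(d)=O(1/d)$.

Rigorous bounds have stayed close to $1/2$. On the lattice, Kesten \cite{K} obtained concentration at the scale $\sqrt{|v|}$. Benjamini, Kalai and Schramm \cite{BKS} gained a logarithm in the variance, and Benaïm and Rossignol \cite{BR} proved exponential concentration at the scale $\sqrt{|v|/\log|v|}$; see also \cite{DHS}. For the model above, Basu, Sidoravicius and Sly \cite{BSS} gained a small power in the plane. Armstrong and Bou-Rabee \cite{AB} did so in every dimension, using the modified Poincaré inequality of \cite{BR}. The value $1/3$ has recently been announced in the plane (see the account in \cite{Sp}). Our main result, Theorem \ref{main}, is that
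$$\PP\big(|T(0,v)-\mu|v||>y|v|^{\alpha}\big)\leq 2e^{-cy}\;,\qquad \alpha=\frac{e^{C\sqrt{\log d}}}{d}=d^{-1+o(1)}\;.$$

As in \cite{BSS,AB}, the proof is an induction on scales. What is new is the induction step: multiplying the length by $\exp(d^{1-o(1)})$ multiplies the fluctuations by at most a power of $d$. To prove it, we tilt the environment by an exponential of the passage time and suppose that this has a large effect. We show that the geodesic is then covered by \emph{links}, intervals on which it does little better than a fresh passage between the same two points. In a chain of links, one may discard the environment of the odd links, or that of the even links, and keep a nearly optimal path. Each of the two remaining parts confines the position of the geodesic to a short list. But these parts are independent, and in high dimension two independent short lists are disjoint.

Several ingredients are borrowed. Shears are used as in Bakhtin, Cator and Khanin \cite{BCK}, and averaging over them is a relative of the randomisation in \cite{BKS,BR}. Lemma \ref{regen} rests on the principle that growth of the partition function forces localisation, known for directed polymers \cite{CH,CSY,JL}. Conditioning on a geodesic through the FKG inequality is classical, and Lemma \ref{unif} adapts a chaining argument of \cite{AB}.

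Section \ref{s2} introduces a directed model and its tilted measures. Section \ref{s3} shows that a moderate effect of the tilt becomes much larger when the tilt is multiplied by a constant. Section \ref{s4} proves a concentration inequality for the directed model, and Section \ref{s5} applies it to First Passage Percolation.

\paragraph{Notation}
We write $B(r)$ for the closed ball of radius $r$ about $0$ in $\RR^d$, $\langle\cdot,\cdot\rangle$ for the $L^2$ product in time, and $\|X\|=\inf\{c>0:\EE e^{|X|/c}\leq2\}$ for a random variable $X$. We set
$$\kappa=e^{\sqrt{\log d}},\quad s=d\kappa^{-C_0},\quad n_0=\lfloor e^s\rfloor,\quad N=4n_0,\quad \eps=d^{-5},\quad \eta=e^{-d^{20}}.$$
The absolute constant $C_0\geq3$ is fixed in Lemma \ref{valley}. In the proofs, $C$ and $c$ are absolute constants independent of $C_0$, and $d$ is assumed large. Thus $\kappa$ exceeds any fixed power of $\log d$ and is smaller than any fixed power of $d$, and $N+1\leq e^{2s}$.

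\section{Tilted measures for directed paths}\label{s2}

\begin{defi}\label{adm}
A random continuous function $\xi:\RR^d\times\RR^d\to[-\eps,\eps]$ is an \emph{admissible kernel} if the following holds.
\begin{description}
\item[(i)] There is a locally finite set of \emph{sites} in $[0,1]\times\RR^d$ carrying independent variables, each positively associated in a partially ordered space. The value $\xi(x,y)$ is a nondecreasing function of the variables at the sites $(u,z)$ with $|z-x-u(y-x)|<\eps$.
\item[(ii)] The law of $\xi$ is invariant under $(x,y)\mapsto(x+a,y+a)$ and $(x,y)\mapsto(-x,-y)$.
\item[(iii)] For $|b|\leq e^d$, the function $\xi(x,y+b)$ can be coupled with a copy of $\xi$ so that, with probability at least $1-\eta$, they differ by at most $\eta$ on $B(e^d)^2$.
\end{description}
\end{defi}

Let $\xi_1,\xi_2,\dots$ be independent copies of an admissible kernel, $\xi_i$ being attached to the step $[i-1,i]$. Time intervals have integer endpoints in $[0,N]$. A \emph{path} is a continuous map $\gamma:[a,b]\to\RR^d$ which is affine on each step. Its \emph{score} is the sum of its rewards minus its kinetic energy:
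$$S(\gamma)=\sum_{a<i\leq b}\xi_i(\gamma_{i-1},\gamma_i)-\frac12\int_a^b|\gamma'|^2\;.$$
Let $G(a,x;b,y)$ be the best score of a path from $(a,x)$ to $(b,y)$, and $G_t=G(0,0;t,0)$. A path \emph{uses} the sites listed in (i) for its steps. Two paths \emph{meet} in an interval if they are within $2\eps$ of each other at some real time in it. Otherwise they use no common site there.

A \emph{problem} on $[0,t]$ is a random variable
$$F=\max_\gamma\,[h(\gamma_0)+S(\gamma)+g(\gamma_t)]\;,$$
where $h,g:\RR^d\to[-\infty,\infty)$ are upper semicontinuous, finite somewhere, and equal to $-\infty$ outside $B(N)$. The bracket is the \emph{value} of the path. The \emph{geodesic}, denoted by $\gamma$, is the lexicographically first maximiser. Since rewards are bounded, it stays in $B(2N)$, and in $B(N)$ when $F=G_t$. All paths that matter below have endpoints and kinetic energy bounded by a fixed power of $N$, so they stay in $B(e^d/4)$.

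For $\lambda\in[1/d,1]$ we define
$$\Lambda(\lambda)=\log\EE e^{\lambda F},\qquad Z=\lambda F-\Lambda(\lambda),\qquad d\QQ_\lambda=e^{Z}d\PP\;.$$
When $F=G_t$ we write $b_\lambda(t)$ for $\Lambda(\lambda)$.

\subsection{Shears}

For a path $V$ in $B(e^d/4)$, put $\xi^V_i(x,y)=\xi_i(x+V_{i-1},y+V_i)$. A superscript $V$ indicates a quantity computed with these kernels. Then
\begin{equation}\label{shear}
S^V(\gamma-V)=S(\gamma)+\langle V',\gamma'\rangle-\tfrac12\langle V',V'\rangle\;.
\end{equation}
By (ii) and (iii) we may couple $\xi^V$, independently at each step, with a sequence $\tilde\xi$ having the original law. Outside an event of probability $N\eta$, all scores in $B(e^d)$ agree up to $N\eta$. We call this the \emph{shear coupling}. Altering one kernel changes a problem by at most $2\eps$. So the exceptional event still has probability at most $2N\eta$ after tilting by $e^{\lambda F^V}$ or by $e^{\lambda\tilde F}$, and
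\begin{equation}\label{inv}
\tfrac12\,\EE e^{\lambda F}\leq\EE e^{\lambda F^V}\leq2\,\EE e^{\lambda F}\;.
\end{equation}
Taking $V$ affine gives, for $x,y\in B(e^d/4)$,
\begin{equation}\label{p2p}
\Big|\log\EE e^{\lambda G(0,x;t,y)}-b_\lambda(t)+\frac{\lambda|x-y|^2}{2t}\Big|\leq1\;.
\end{equation}

\begin{lemm}\label{gauss}
For every problem and every $v\in L^2([0,t];\RR^d)$ of mean zero,
$$\EE^{\QQ_\lambda}e^{\lambda\langle v,\gamma'\rangle}\leq2e^{\lambda\langle v,v\rangle/2}\;.$$
If $e_1,\dots,e_m$ are real, orthonormal and of mean zero, and $x_i=\int e_i\gamma'\in\RR^d$, then
\begin{equation}\label{chi2}
\EE^{\QQ_\lambda}\exp\Big(\frac38\lambda\sum_i|x_i|^2\Big)\leq2^{md+1}\;.
\end{equation}
When $F=G_t$, the means need not vanish.
\end{lemm}
\begin{proof}
We may replace $v$ by its average on each step. Let $V$ be its primitive, which vanishes at $0$ and $t$. By (\ref{shear}), $F^V\geq F+\langle v,\gamma'\rangle-\langle v,v\rangle/2$, and (\ref{inv}) gives the first bound. If $V$ leaves $B(e^d/4)$, that bound is trivial, because then $\langle v,\gamma'\rangle\leq\langle v,v\rangle/2$. For (\ref{chi2}), take $v=\sum_ie_ig_i$ and integrate over independent Gaussian vectors $g_i$ of covariance $\frac3{4\lambda}\mathrm{Id}$. For the last assertion, note that $\gamma'$ itself has mean zero.
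\end{proof}

Call a path \emph{regular} (for $\lambda$) if $|\gamma_a-\gamma_b|^2\leq10d|a-b|/\lambda$ for all integers $a,b$. By (\ref{chi2}) and a union bound,
\begin{equation}\label{reg}
\QQ_\lambda(\text{the geodesic of $G_t$ is not regular})\leq e^{-d}\;.
\end{equation}
Let $\psi(\lambda)=b_\lambda(N)/(\lambda N)$. This function is nondecreasing, and $|\psi|\leq\eps$.

\begin{lemm}\label{add}
For a problem on $[0,t]$, let $F^\circ=\max_{x,y}[h(x)+g(y)-|x-y|^2/2t]$. Then
$$|\Lambda(\lambda)-\lambda F^\circ-\lambda\psi(\lambda)t|\leq d^2\;.$$
\end{lemm}
\begin{proof}
Take a $\frac1{30N}$-net of $B(2N)$ with at most $e^{Cds}$ points. Moving one vertex of a geodesic to the net changes its score by at most $1$. Summing over the net and using (\ref{p2p}), we get
$$-1\leq\Lambda(\lambda)-\lambda F^\circ-b_\lambda(t)\leq P\;,\qquad 0\leq b_\lambda(t+t')-b_\lambda(t)-b_\lambda(t')\leq P\;,$$
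for $t+t'\leq N$, with $P=Cds$. Let $a(t)=b_\lambda(t)-\lambda\psi(\lambda)t$, so that $a(N)=0$, and let $t$ maximise $|a|$. If $t\leq N/2$, then $|a(2t)|\geq2|a(t)|-P$. Otherwise $|a(2N-2t)|\geq2|a(t)|-3P$. Hence $\max|a|\leq3P$, and $4P\leq d^2$.
\end{proof}

\subsection{Resampling}

For a union of steps $B$, let $\EE_B$ denote integration over the environment of these steps, and put
$$Z(B)=\lambda F-\log\EE_Be^{\lambda F}\;.$$
Let $\mathcal F_u$ be generated by the first $u$ steps, and let $M_u=\EE(e^{\lambda F}\,|\,\mathcal F_u)$. Define $\pi(B)$ as the sum of $\log(M_i/M_{i-1})$ over the steps $[i-1,i]$ of $B$. Each term is at most $2\eps$ in absolute value, and $\pi([0,t])=Z$.

\begin{lemm}\label{res}
\begin{description}
\item[(a)] If $A\subset B$, then $\QQ_\lambda(\pi(A)\geq Z(B)+y)\leq e^{-y}$.
\item[(b)] If $\theta\geq\lambda$ and $\frac\lambda\theta\Lambda(\theta)-\Lambda(\lambda)\geq a+1$ with $a\geq0$, then $\QQ_\theta(Z\geq a)\geq1/2$.
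\item[(c)] Let $\Gamma$ be the set of sites used by the geodesic. Under $\PP$ or $\QQ_\lambda$, condition on $\Gamma$, on its variables, and on the environment outside $B$. This determines $\gamma$ and $F$, and the remaining variables are stochastically dominated by independent copies with the original laws.
\end{description}
\end{lemm}
\begin{proof}
(a) The function $\EE_Be^{\lambda F}$ does not depend on the steps of $A$. Integrating these from last to first gives $\EE_Ae^{\pi(A)}=1$. So $e^{\pi(A)-Z(B)}$ has $\QQ_\lambda$-mean $1$.

(b) With $Z=\theta F-\Lambda(\theta)$, we have $\QQ_\theta(Z<a)\leq e^{a}\,\EE e^{\lambda Z/\theta}\leq e^{-1}$.

(c) Fix a finite set of sites $\Gamma_0$. Let $\gamma_0$ be the first maximiser in the closed set of paths that use only sites of $\Gamma_0$. It is determined by the variables on $\Gamma_0$. We have $\Gamma=\Gamma_0$ exactly when $\gamma_0$ uses all of $\Gamma_0$ and $\gamma=\gamma_0$. The latter event is decreasing in the other variables, which are associated. Finally, the density $e^Z$ is constant under the conditioning.
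\end{proof}

\section{An amplification inequality}\label{s3}

Put $H_0=\kappa^2s$. We show that if $Z$ can be large, then many components of the geodesic carry kinetic energy of order $d/\lambda$, and that a stronger tilt profits from straightening them.

\begin{prop}\label{amp}
There is an absolute constant $L\geq2$ with the following property. For every problem, $\lambda\in[1/d,1/L]$ and $H\in[H_0,d^{12}]$, if $\QQ_\lambda(Z\geq H)\geq e^{-10s}$, then
$$\tfrac1L\Lambda(L\lambda)-\Lambda(\lambda)\geq\kappa H+1\;,\quad\text{and hence}\quad\QQ_{L\lambda}(Z\geq\kappa H)\geq\tfrac12\;.$$
\end{prop}
\begin{proof}
Write $\QQ=\QQ_\lambda$. Let $\delta$ be a small absolute constant, fixed in Step 4, and let $K$ be a power of two, large in terms of $\delta$.

\medskip\noindent{\bf Step 1: tents.}
A \emph{triple} consists of three intervals in increasing order, each gap being at least $K/2$ times the length of both intervals adjacent to it. For real $a,b,c$ in the three intervals, let $e_{abc}$ be the $L^2$-normalisation of
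$$\frac{\II_{[a,b]}}{b-a}-\frac{\II_{[b,c]}}{c-b}\;.$$
Let $e$ be the function obtained from the three left endpoints. If $(a,b,c)$ is parametrised affinely by $[0,1]^3$, the map $e_{abc}\in L^2$ is $\frac12$-Hölder with constant $C/\sqrt K$. In particular $\langle e_{abc},e\rangle\geq1/2$. We claim that, with probability at least $1-e^{-d}$, all triples satisfy
\begin{equation}\label{osc}
\sqrt\lambda\sum_{j=1}^d\sup_{a,b,c}\Big|\int(e_{abc}-e)\gamma_j'\Big|\leq\frac{\delta d}2\;,
\end{equation}
where $\gamma_j'$ is the $j$-th coordinate of $\gamma'$.

The left side is the supremum of $\sqrt\lambda\langle v,\gamma'\rangle$ over the functions $v$ with coordinates $\pm(e_{a_jb_jc_j}-e)$. This set contains $0$, has diameter at most $D=C\sqrt{d/K}$, and has covering numbers $\mathcal N(r)\leq(CD/r)^{7d}$. The increments are subgaussian by Lemma \ref{gauss}. Dudley's inequality \cite[Theorem 8.1.6]{V} bounds the supremum by $C\int_0^D\sqrt{\log\mathcal N(r)}\,dr+CD\sqrt y$ outside probability $2e^{-y}$. For $y=2d$ this is $Cd/\sqrt K$. There are at most $e^{12s}$ triples, so the claim follows.

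\medskip\noindent{\bf Step 2: choice of triples.}
Let $s_1=\kappa s$ and $m_0=\lfloor H/s_1\rfloor$. Suppose $Z\geq H$. For $0\leq i\leq m_0$, let $u_i$ be the first integer with $\pi([0,u_i])\geq is_1$, and let $U=\{u_0,\dots,u_{m_0},t\}$.

Start from the smallest interval $[0,2^J]$ containing $[0,t]$. Repeatedly bisect every interval whose length exceeds both $K$ and its distance to $U$. At most $4|U|$ intervals of each generation are bisected. Cut each resulting \emph{leaf} into $K$ equal \emph{pieces}, and keep those in $[0,t]$. There are at most $Cm_0s$ pieces, and the points of $U$ are endpoints of pieces.

If two pieces are separated by at least $4K$ others, their gap is at least $K/2$ times the length of each. This is clear for a piece of length $1$. A leaf of length $l>K$ is at distance at least $l$ from $U$, while any leaf of length $l'$ lies within $4l'$ of $U$. So the pieces within $l/2$ of the former have length at least $l/(8K)$, which proves the assertion.

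Give a piece $A$ the weight $\min(\pi(A)_+,s_1)$. Each $[u_{i-1},u_i]$ has total weight at least $s_1/2$. The pieces of weight below $\sqrt\kappa$ contribute at most $m_0s_1/4$ in all. So for some $w=2^j\sqrt\kappa\leq s_1$ with $j\geq0$, there are $\lceil m_0s_1/(16w\log d)\rceil$ pieces with $\pi\geq w$. Keep every $5K$-th of these, and group them consecutively in threes. We obtain $m$ triples with disjoint spans, where
$$cH/\log d\leq mw\leq H\;.$$
This construction has at most $e^{Cm_0s}\leq e^{CH/\kappa}$ possible outcomes. Hence we can fix $w$ and the $m$ triples so that the event
$$E_0=\{Z\geq0,\ (\ref{osc})\text{ holds, and }\pi(A)\geq w\text{ for all $3m$ pieces}\}$$
has $\QQ(E_0)\geq e^{-mw/1000}$. Let $e_1,\dots,e_m$ be the functions $e$ of these triples. They are orthonormal.

\medskip\noindent{\bf Step 3: nearly optimal paths meet the geodesic.}
Let $E_1$ be the event that every path of value at least $F-mw/(4\lambda)$ meets $\gamma$ in all three pieces of at least $m/2$ triples. For a union of pieces $B$, let $F_B$ be the best value of a path using no site of $\Gamma$ in $B$. On $E_0\setminus E_1$, one of at most $4^m$ sets $B$ satisfies
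$$\big[\lambda F_B-\log\EE_Be^{\lambda F}\big]+\big[\pi(B)-Z(B)\big]=\lambda(F_B-F)+\pi(B)\geq mw/4\;.$$
By parts (c) and (a) of Lemma \ref{res}, each bracket reaches $y$ with probability at most $e^{-y}$. Thus $\QQ(E_0\setminus E_1)\leq2\cdot4^me^{-mw/8}$.

\medskip\noindent{\bf Step 4: many triples carry kinetic energy.}
Let $X_{ij}=\sqrt\lambda\sup|\int e_{abc}\gamma_j'|$, the supremum being over the $i$-th triple. Call this triple \emph{cold} if $\sum_jX_{ij}\leq\delta d$. We show that
\begin{equation}\label{cold}
\QQ(E_1,\text{ at least $3m/4$ triples are cold})\leq e^{-mw/200}\;.
\end{equation}
Let $d'=\lfloor w/100\rfloor$, and fix $\lfloor d/d'\rfloor$ disjoint blocks of $d'$ coordinates. A cold triple has a block on which $\sum_jX_{ij}\leq2\delta d'$. Fix a set $\mathcal C$ of at least $3m/4$ triples and a block for each; there are at most $(d+1)^m$ choices. Let $E_2$ be the event that $E_1$ and these block bounds hold.

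We also need a relaxed event $E_2'$. It asks for a path of value at least $F-1/\lambda$ which obeys the block bounds, and which is met in all three pieces of at least $m/4$ triples of $\mathcal C$ by every path of value at least $F-mw/(5\lambda)$.

Let $v=(v_i)_{i\in\mathcal C}$ be uniform in the cube where $v_i$ is supported in its block and $|v_i|_\infty\leq\lambda^{-1/2}$. Let $V$ be the primitive of $\sum_ie_iv_i$. The shear coupling gives
\begin{equation}\label{avg}
\EE[e^{\lambda F};E_2]\leq2\,\EE[e^{\lambda F^V};\xi^V\in E_2']+2N\eta\,\EE e^{\lambda F}\;.
\end{equation}
Fix the environment. Suppose that $\xi^V$ and $\xi^{\bar V}$ both belong to $E_2'$, with witnesses $\sigma$ and $\bar\sigma$. By (\ref{shear}) and the block bounds, the path $\bar\sigma+\bar V-V$ has value at least $F^{\bar V}-4md'/\lambda$ in $\xi^V$. In the same way, both $F^{\bar V}$ and $F$ are at least $F^V-4md'/\lambda$. Since $8d'\leq w/5$, the path $\bar\sigma+\bar V-V$ meets $\sigma$ in all three pieces of at least $m/4$ triples of $\mathcal C$.

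For such a triple $i$, let $a,b,c$ be meeting times. The integral of $e_{abc}$ against the derivative of the difference of the two paths has norm at most $6\eps$. Looking at the coordinates of the block, we get
$$\tfrac12\sqrt\lambda\,|v_i-\bar v_i|_1\leq4\delta d'+6\eps\sqrt d\leq5\delta d'\;.$$
An $\ell^1$-ball of radius $10\delta d'$ fills a fraction at most $(30\delta)^{d'}$ of $[-1,1]^{d'}$. So the set of $v$ with $\xi^V\in E_2'$ has probability at most $2^m(30\delta)^{md'/4}$. Now (\ref{avg}) gives
$$\QQ(E_2)\leq2e^{4md'}2^m(30\delta)^{md'/4}+2N\eta\leq e^{-2md'}$$
if $\delta$ is small. Since $d'\geq\sqrt\kappa/200$, summing over the choices proves (\ref{cold}).

\medskip\noindent{\bf Step 5: conclusion.}
Let $E_3$ be the part of $E_0$ where at least $m/4$ triples are not cold. By Steps 2--4, $\QQ(E_3)\geq e^{-md}$. On $E_3$, (\ref{osc}) and the Cauchy--Schwarz inequality give $\lambda\sum_i|\int e_i\gamma'|^2\geq\delta^2md/16$. Take $L=256/\delta^2$ and apply (\ref{chi2}) at $L\lambda$. Since $Z\geq0$ on $E_3$,
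$$2^{md+1}e^{\Lambda(L\lambda)}\geq e^{6md}\,\EE[e^{L\lambda F};E_3]\geq e^{5md}e^{L\Lambda(\lambda)}\;.$$
Finally, $md\geq cHd/(\kappa s\log d)\geq L(\kappa H+1)$. The last assertion of the proposition follows from Lemma \ref{res}(b).
\end{proof}

\section{A concentration inequality for directed paths}\label{s4}

\begin{theo}\label{dir}
For $d$ large and every admissible kernel, there is $\psi_0\in[-\eps,\eps]$ such that
$$\|G_t-\psi_0t\|\leq d^6\qquad\text{for all integers }t\leq n_0\;.$$
\end{theo}

The main part of the proof is to establish that
\begin{equation}\label{goal}
\QQ_{1/d}(Z\geq d)\leq1/2\qquad\text{for }F=G_t,\ t\leq n_0\;.
\end{equation}
Suppose that (\ref{goal}) fails for $t=n_1$. Put
$$p=L^{\lceil10\sqrt{\log d}\rceil}\leq\kappa^C,\qquad\lambda=p/d,\qquad\lambda'=p\lambda,\qquad\Delta=\psi(\lambda')-\psi(\lambda)\;.$$
Iterating Proposition \ref{amp} from $H=H_0$, we find that $\frac1Lb_{L\theta}(n_1)-b_\theta(n_1)\geq2d^{10}$ for $\theta=\lambda/L$ and for $\theta=\lambda$. Lemmas \ref{add} and \ref{res}(b) then give
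\begin{equation}\label{big}
\lambda'\Delta n_1\geq d^{10},\qquad\QQ_\lambda(Z\geq d^{10})\geq1/2\quad\text{for }F=G_n,\ n_1\leq n\leq N\;.
\end{equation}
Define
$$t_0=\lceil d^4/(\lambda'\Delta)\rceil,\qquad t_1=d^2t_0,\qquad r_0^2=10dt_0/\lambda'\;.$$
Then $\lambda'\Delta t_1\leq2d^6$, $t_1\leq n_1/d^3$ and $r_0^2/t_1\leq1/\lambda$.

\subsection{A short path with a large score}

\begin{lemm}\label{regen}
There is an integer $\ell\in[1,t_0]$ such that, with $\PP$-probability at least $e^{-d/2}$, some path on $[0,\ell]$ starts at $0$, stays in $B(r_0)$, and has score at least $\psi(\lambda)\ell+d/(10\lambda')$.
\end{lemm}
\begin{proof}
Let $t$ maximise $b_{\lambda'}(t)-\lambda'\psi(\lambda)t$ over $[1,t_0]$. We work with $F=G_t$, the tilt $\lambda'$ and $\QQ'=\QQ_{\lambda'}$. By Lemma \ref{add} the maximum is at least $d^4-d^2$, so $\frac1pb_{\lambda'}(t)-b_\lambda(t)\geq d+1$ and $\QQ'(Z\geq d)\geq1/2$. The increments of $\pi$ are at most $2\eps$. Hence, for some fixed $\ell$, the event $E=\{d/8\leq\pi([0,\ell-1])\leq d/4\}$ satisfies
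\begin{equation}\label{jump}
\QQ'\big(E,\ M_\ell\geq e^{1/N}M_{\ell-1}\big)\geq1/(2N)\;.
\end{equation}
Necessarily $\ell\geq d^4$.

Let $\varrho=d/\sqrt{\lambda'}$. Let $q_z$ be the $\QQ'$-probability, given $\mathcal F_\ell$, that the $\eps$-neighbourhood of the segment $[\gamma_{\ell-1},\gamma_\ell]$ intersects the cube $z+[0,\varrho)^d$. Put $q_*=\sup_zq_z$. After resampling the sites of step $\ell$ above this cube, the new value of $M_\ell$ is at least $(1-q_z)M_\ell$. Apply the Efron--Stein inequality to a tiling by such cubes, and average over its translates:
$$\frac{\Var(\sqrt{M_\ell}\,|\,\mathcal F_{\ell-1})}{M_{\ell-1}}\leq\EE^{\QQ'}\Big[\varrho^{-d}\!\int q_z^2\,dz\,\Big|\,\mathcal F_{\ell-1}\Big]\leq\EE^{\QQ'}[q_*Y\,|\,\mathcal F_{\ell-1}]\;.$$
Here $Y=\exp(1+\sqrt d\,|\gamma_\ell-\gamma_{\ell-1}|/\varrho)$ bounds $\varrho^{-d}$ times the volume of the set of $z$ whose cube is intersected. By (\ref{chi2}) and Jensen's inequality, $\EE^{\QQ'}Y^2\leq C$.

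The conditional mean of $(\sqrt{M_\ell}-\sqrt{M_{\ell-1}})^2$ is at most twice the above variance. On the event in (\ref{jump}), this square is at least $M_\ell/(9N^2)$. So $\EE^{\QQ'}[\II_Eq_*Y]\geq cN^{-3}$, and by Cauchy--Schwarz $\QQ'(E,\,q_*>N^{-4})\geq N^{-7}$. Together with (\ref{reg}), this yields an event $E'\subset E$ in $\mathcal F_\ell$, with $\QQ'(E')\geq N^{-8}$, on which some $z$ satisfies
$$\QQ'\big(\gamma\text{ regular},\ |\gamma_\ell-z|\leq2\sqrt d\,\varrho\ \big|\ \mathcal F_\ell\big)\geq N^{-5}\;.$$

A regular geodesic stays in $B(r_0)$. Let $R$ be the best score of a path on $[0,\ell]$ which starts at $0$ and stays in $B(r_0)$. For $|x-z|\leq2\sqrt d\,\varrho$, joining $z$ to $x$ by a segment shows that
$$G(\ell,x;t,0)\leq G(\ell-d^4,z;t,0)+1/\lambda'\;.$$
The left side is independent of $\mathcal F_\ell$. So on $E'$, by (\ref{p2p}) and the choice of $t$,
$$N^{-5}M_\ell\leq e^{\lambda'R+b_{\lambda'}(t-\ell+d^4)+2}\leq M_0\,e^{\lambda'R-\lambda'\psi(\lambda)\ell+3}\;.$$
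Since $\log(M_\ell/M_0)\geq d/8-1$, the score $R$ is as large as required. Finally, $\PP(E')=\EE^{\QQ'}[\II_{E'}M_0/M_\ell]\geq N^{-8}e^{-d/4-1}\geq e^{-d/2}$.
\end{proof}

Since $n_1/\ell\geq d^5$, Lemma \ref{add} lets us fix $n\in[n_1,2n_1]$ with
\begin{equation}\label{insert}
b_\lambda(n+\ell)\leq b_\lambda(n)+\lambda\psi(\lambda)\ell+1\;.
\end{equation}
Until (\ref{goal}) is proved, $F=G_n$ and $\QQ=\QQ_\lambda$.

\subsection{Links}

An interval $I=[a,b]\subset[0,n]$ is a \emph{link} if
$$\lambda S(\gamma|_I)+\frac{\lambda|\gamma_b-\gamma_a|^2}{2|I|}\leq b_\lambda(|I|)+2H_0\;.$$
By (\ref{p2p}), a link satisfies $Z(I)\leq2H_0+1$.

\begin{lemm}\label{cover}
With $\QQ$-probability at least $1-e^{-s}$, every interval $W\subset[0,n]$ of length $t_1$ is contained in a link.
\end{lemm}
\begin{proof}
Fix $W$. Given the environment outside $W$, $F$ is a problem on $W$ and $\QQ$ is its tilted measure. Suppose that the conditional probability of $\{Z(W)\geq H_0\}$ were at least $e^{-10s}$. Iterating Proposition \ref{amp} would give $\frac1L\Lambda(\lambda')-\Lambda(\lambda'/L)\geq d^{10}$ for this problem. But Lemma \ref{add} bounds this difference by $\lambda'\Delta t_1+2d^2\leq3d^6$. Hence $\QQ(Z(W)\geq H_0)\leq e^{-10s}$.

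Resample $W$ according to $\PP$, and mark the new quantities with $\sharp$. By the above and (\ref{reg}), outside probability $2e^{-10s}$ the geodesic $\gamma$ is regular and
\begin{equation}\label{low}
\EE^\sharp\big[e^{\lambda(F^\sharp-F)};\gamma^\sharp\text{ regular}\big]\geq\tfrac12e^{-H_0}\;,
\end{equation}
where $\EE^\sharp$ integrates the new variables.

Suppose that $\gamma$ and $\gamma^\sharp$ are both regular. Let $[a,a+1]$ be the last step before $W$ in which they meet, and $[b-1,b]$ the first such step after $W$. These exist because the paths have the same endpoints. If $W$ touches an end of $[0,n]$, take that end instead, and omit the corresponding exchange below.

Exchange the vertices of the two paths at times $a+1,\dots,b-1$. With $D=\gamma-\gamma^\sharp$, the total kinetic energy increases by $D_a\cdot D_{a+1}+D_{b-1}\cdot D_b$. Since $|D|\leq2\eps$ somewhere in each of the two steps, each term is at most $4\eps^2+2\eps\sup|D'|\leq1/4$. The hybrid that follows $\gamma$ in $W$ has score at most $F$ in the original environment. So the other hybrid has score at least $F^\sharp-1$ in the new one. It agrees with $\gamma$ outside $I=[a,b]$. In $I\setminus W$ it uses no site of $\Gamma$, except in the two exchange steps.

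Now resample also the sites of $\Gamma$ outside $W$, and let $G^*$ be computed in the resulting environment. We have shown that
$$F^\sharp-F\leq2+\max_{[a,b]\supset W}\big[G^*(a,\gamma_a;b,\gamma_b)-S(\gamma|_{[a,b]})\big]\;.$$
Condition on $\Gamma$ and its variables. By Lemma \ref{res}(c), the last environment is dominated by $\PP$. If $\gamma$ is regular and no link contains $W$, then (\ref{p2p}) bounds the conditional mean of the left side of (\ref{low}) by $N^2e^{3-2H_0}$. Markov's inequality and a union bound over $W$ finish the proof.
\end{proof}

A \emph{chain} is a sequence of intervals $I_i=[a_i,b_i]\subset[0,n]$ of length at least $t_1$, with $(a_i)$ and $(b_i)$ increasing and $a_{i+1}\leq b_i<a_{i+2}$. Let $k=\lceil10^9p\rceil$. A \emph{valley} is a chain $I_{-k},\dots,I_k$ such that $|I_i|\geq|I_0|/2$ for all $i$.

\begin{lemm}\label{valley}
With $\QQ$-probability at least $1-e^{-s}$, no valley consists of links.
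\end{lemm}
\begin{proof}
Put $\nu=d/(100p)$. We fix $C_0$ so that $100kH_0\leq\nu$, which is possible because $p\leq\kappa^C$. There are then at most $e^{\nu/2}$ valleys. Fix one. By (\ref{reg}), it suffices to show that
\begin{equation}\label{one}
\QQ(\gamma\text{ is regular and all the $I_i$ are links})\leq5e^{-\nu}\;.
\end{equation}

\medskip\noindent{\bf Two reduced problems.}
For $j\in\{0,1\}$, let $B_j$ be the union of the $I_i$ with $i\equiv j$ modulo $2$. For a path $\sigma$ from $(0,0)$ to $(n,0)$, let $S_j(\sigma)$ be its score after the total reward on each such $I_i$ is replaced by the constant $(b_\lambda(|I_i|)-1)/\lambda$. Put
$$f_j(x)=\max\{S_j(\sigma):\sigma_{a_j}=x\}\;,\qquad F_j=\max f_j\;.$$
These depend only on the environment outside $B_j$. Crossing the intervals of $B_j$ optimally and using (\ref{p2p}), we get
\begin{equation}\label{jen}
e^{\lambda F_j}\leq\EE_{B_j}e^{\lambda F}\;.
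\end{equation}
If all the $I_i$ are links, straightening $\gamma$ on the intervals of $B_j$ gives
\begin{equation}\label{near}
f_j(\gamma_{a_j})\geq F-\nu/\lambda\;.
\end{equation}

\medskip\noindent{\bf The high level sets of $f_j$ are small.}
Let $r^2=10d|I_0|/\lambda$, so that $r\geq2r_0$. Let $y_j$ be the largest $y$ such that $\{f_j\geq y\}$ contains $\lceil e^d\rceil$ points at mutual distances at least $2r$. For $y>y_j$, this level set is covered by at most $e^d$ balls of radius $2r$. We claim that
\begin{equation}\label{list}
\EE e^{\lambda y_j}\leq e^{-9\nu}\,\EE e^{\lambda F}\;.
\end{equation}

Condition on the environment outside $B_j$. Take $\lceil e^d\rceil$ such points $x$ at level $y_j$, with optimal paths $\sigma^x$. Insert $\ell$ new independent steps at time $a_j$. For each $x$, consider the event that these steps contain a path as in Lemma \ref{regen}, translated to start at $x$, whose displacement has nonnegative scalar product with the increment of $\sigma^x$ over $I_j$. By (ii), this event has probability at least $\frac12e^{-d/2}$. By (i), these events are independent. So one of them occurs with probability at least $1/2$.

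In that case, follow $\sigma^x$ until time $a_j$, then the new path, then $\sigma^x$ again, crossing each interval of $B_j$ optimally. The new path scores at least $\psi(\lambda)\ell+10\nu/\lambda$. Its displacement raises the quadratic term of (\ref{p2p}) for $I_j$ by at most $\lambda r_0^2/(2t_1)\leq1$. Integrating over $B_j$, we obtain
$$e^{b_\lambda(n+\ell)}\geq\tfrac12e^{\lambda\psi(\lambda)\ell+10\nu-1}\,\EE e^{\lambda y_j}\;.$$
With (\ref{insert}), this proves (\ref{list}).

\medskip\noindent{\bf They avoid any given small set.}
Let $W=B_0\cup B_1$ and $q=\lambda^{-1}\log\EE_We^{\lambda F}$. Write $\PP_W$ for $\PP$ conditioned on the environment outside $W$. Let $X$ be a fixed closed set covered by at most $e^d$ balls of radius $3r$. We claim that
\begin{equation}\label{avoid}
\PP_W\big(\max_Xf_0\geq q-2\nu/\lambda\big)\leq2\,\PP_W(y_0\geq q-3\nu/\lambda)+3e^{-d}\;.
\end{equation}

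For $z\in B(101r)$, let $V_z$ vanish outside $W$, equal $z$ at $a_0$, and be affine on each side of $a_0$ in $W$. Both sides have length at least $k|I_0|/5$. So the kinetic energy of $V_z$ is at most $\nu/(2\lambda)$. For a given path, the cross term in (\ref{shear}) is nonnegative for one of $V_z$ and $V_{-z}$. By the shear coupling, the left side of (\ref{avoid}) is therefore at most
$$\sum_\pm\PP_W\big(\max_{X\pm z}f_0\geq q-3\nu/\lambda\big)+2N\eta\;.$$
Average over $z$. If $y_0<q-3\nu/\lambda$, the proportion of $z$ for which $X+z$ intersects $\{f_0\geq q-3\nu/\lambda\}$ is at most $e^{2d}(5/101)^d\leq e^{-d}$. This proves (\ref{avoid}).

\medskip\noindent{\bf Proof of (\ref{one}).}
By the definition of $q$, (\ref{jen}) and (\ref{list}), each of the events
$$F\leq q-\nu/\lambda\;,\qquad F\leq F_1-\nu/\lambda\;,\qquad F\leq y_1+3\nu/\lambda$$
has $\QQ$-probability at most $e^{-\nu}$. Let $E$ be the event in (\ref{one}) with these three removed.

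Let $X$ be the closed $r$-neighbourhood of $\{f_1\geq F_1-2\nu/\lambda\}$ if $F_1-2\nu/\lambda>y_1$, and let $X$ be empty otherwise. On $E$, (\ref{near}) shows that the first case holds and that $\gamma_{a_1}$ belongs to this level set. Since $\gamma$ is regular and $a_1-a_0\leq|I_0|$, we get $\gamma_{a_0}\in X$. Using (\ref{near}) again,
$$\EE[e^{\lambda F};E]\leq e^\nu\,\EE\big[e^{\lambda F_1};\max_Xf_0\geq q-2\nu/\lambda\big]\;.$$
Every step of $W$ lies in $B_0$ or in $B_1$. So under $\PP_W$ the pair $(F_1,X)$ is independent of $f_0$. Also $\EE_We^{\lambda F_1}\leq e^{\lambda q}$ by (\ref{jen}). Applying (\ref{avoid}) and then (\ref{list}),
$$\QQ(E)\leq2e^{4\nu}\frac{\EE e^{\lambda y_0}}{\EE e^{\lambda F}}+3e^{\nu-d}\leq2e^{-\nu}\;.\qedhere$$
\end{proof}

\subsection{End of the proof of Theorem \ref{dir}}

By (\ref{big}) and Lemmas \ref{cover}, \ref{valley} and \ref{res}(a), the following hold together with positive probability:
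\begin{itemize}
\item $Z\geq d^{10}$;
\item the links of length at least $t_1$ cover $[0,n]$, and no valley consists of links;
\item $\pi(A)\leq Z(I)+10s$ for all intervals $A\subset I$.
\end{itemize}
A minimal cover by such links is a chain, with $m$ members say. Cut $[0,n]$ into $m$ intervals, each contained in a link. This gives $Z\leq m(2H_0+1+10s)\leq md$, so $m\geq d^9$.

Start from the middle link. It is not the centre of a valley, so some link at most $k$ places away is less than half as long. Move to that link and repeat. We can do so $4s$ times without approaching the ends of the chain, and we then reach a length smaller than $1$. This contradiction proves (\ref{goal}).

Now let $\lambda=1/d$, $\psi_0=\psi(\lambda)$ and $t\leq n_0$. Lemma \ref{add} controls the upper tail:
\begin{equation}\label{up}
\EE e^{(G_t-\psi_0t)/d}\leq e^{d^2}\;.
\end{equation}
For the lower tail, note that $\QQ_\lambda(Z<-2)\leq e^{-2}$. By (\ref{goal}) and (\ref{reg}), the event that $-2\leq Z\leq d$ and $\gamma$ is regular has $\QQ_\lambda$-probability at least $1/4$. Its $\PP$-probability is thus at least $e^{-d}/4$. On it, $S(\gamma)\geq\psi_0t-2d^3$, and at integer times
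$$|\gamma_u|\leq h_u:=4d\sqrt{\min(u,t-u)}\;.$$

For $z\in\{0,\dots,9\}^d$, the path $V_u=3h_uz$ has kinetic energy at most $Cd^3s\leq d^4/2$. Let $E_z$ be the event that some path $\sigma$, with $|\sigma_u-V_u|\leq h_u$ at all integer times, scores at least $\psi_0t-d^4$ when its first and last rewards are omitted. By reflection, we may ask that the cross term of (\ref{shear}) have the favourable sign, at the cost of a factor $2$. The shear coupling then gives $\PP(E_z)\geq e^{-d}/9$. The events $E_z$ depend on disjoint sets of sites. Hence
$$\PP(G_t<\psi_0t-2d^4)\leq\exp(-10^de^{-d}/9)\leq e^{-N}\;.$$
Since $|G_t-\psi_0t|\leq N$, this and (\ref{up}) prove the theorem. \qed

\section{Application to isotropic First Passage Percolation}\label{s5}

We return to the model of the introduction. Seen at a large scale and at small angles, the passage times across a slab define an admissible kernel, with rotations playing the role of shears.

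\begin{theo}\label{main}
There is an absolute constant $C$ such that the following holds for every $d\geq1$, with $\alpha=e^{C\sqrt{\log d}}/d$. For each choice of $\omega$, $\zeta$ and $\varphi$, there is $c>0$ such that, for all $v\in\RR^{d+1}$ with $|v|\geq1$ and all $y>0$,
$$\PP\big(|T(0,v)-\mu|v||>y|v|^\alpha\big)\leq2e^{-cy}\;.$$
In particular, $\Var\,T(0,v)=O(|v|^{2\alpha})$ and $\EE T(0,v)-\mu|v|=O(|v|^\alpha)$.
\end{theo}

Write $T_t=T(0,te_1)$. For a slab $P$ of width $t$, let $T_P$ be the passage time for curves inside $P$, with $\rho$ replaced by $\sup\varphi$ within distance $1$ of the faces. It depends only on the noise in $P$. We use three facts from \cite[Lemmas 2.1 and 2.3]{AB}, valid for $t>2$, with constants depending on the model.
\begin{description}
\item[(F1)] $\|T_t-\mu t\|=O(\sqrt{t\log t})$.
\item[(F2)] $T_P\geq T$, and $\|\sup(T_P-T)(X,Y)\|=O(\log^2t)$. The supremum is over $X,Y$ on opposite faces, with $X$ in a given ball of radius $t$ and $|X-Y|\leq\sqrt5\,t$.
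\item[(F3)] Let $P_i=[(i-1)t,it]\times\RR^d$. Let $\widehat T_n$ be the minimum of $\sum_{i\leq n}T_{P_i}(X_{i-1},X_i)$ over the sequences from $0$ to $nte_1$ with $X_i\cdot e_1=it$ and $|X_i-X_{i-1}-te_1|\leq t/4$. Then $\|\widehat T_n-T_{nt}\|=O(n\log^2(nt))$.
\end{description}

\subsection{The induction hypothesis}

For bounded $d$ the theorem is trivial, since we may choose $C$ so that $\alpha\geq1$. For large $d$ we prove it with $\alpha=50(\log d)/s$, which lies in $[1/d,1/10]$. Let
$$\sigma(u)=\min_{m\in\RR}\ \sup_{0\leq u'\leq u}\|T_{u'}-mu'\|\;.$$
We shall prove the following implication for all $A\geq1+\sup\varphi$, and all $t$ beyond a threshold which does not depend on $A$:
\begin{equation}\label{step}
\sigma(u)\leq Au^\alpha\ \text{ for }1\leq u\leq100t\quad\Longrightarrow\quad\sigma(n_0t)\leq A(n_0t)^\alpha\;.
\end{equation}
From now on, $o(\cdot)$ and $O(\cdot)$ refer to $t\to\infty$. They may depend on the model, hence on $d$, but not on $A$.

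Assume the left side of (\ref{step}), and put $\sigma_0=At^\alpha$. If $\sigma_0>t^{0.6}$, the conclusion follows from (F1). So we suppose that $\sigma_0\leq t^{0.6}$.

Let $m_u$ attain $\sigma(u)$, and let $m=m_{100t}$. For $1\leq u\leq u'\leq\min(2u,100t)$, we have $|m_u-m_{u'}|\,u\leq3Au^\alpha$. Summing over dyadic scales and using isotropy, we find that $D(X,Y)=T(X,Y)-m|X-Y|$ satisfies
\begin{equation}\label{hyp}
\|D(X,Y)\|\leq CA(1+|X-Y|)^\alpha\qquad\text{if }|X-Y|\leq100t\;.
\end{equation}
By (F1), $m=\mu+o(1)$.

Let $U_*$ be the supremum of $|D(X,Y)|$ over $|X|,|Y|\leq t^2$ with $|X-Y|\leq t^{0.99}$. Since $T$ is Lipschitz, a union bound over integer points gives $\|U_*\|=o(\sigma_0)$. For longer distances, put
$$w_0=\sqrt{t\sigma_0/m}\;,\qquad\mathcal B(R)=[-t,2t]\times B(Rw_0)\;.$$
Let $U(R)$ be the supremum of $|D(X,Y)|$ over $X,Y\in\mathcal B(R)$ with $|X-Y|\leq4t$.

\begin{lemm}\label{unif}
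For $t$ large and $1\leq R\leq t$, we have $\EE\exp\big(U(R)/(d^5\sigma_0)\big)\leq2R$.
\end{lemm}
\begin{proof}
If $R\geq t^{0.1}$, a union bound over integer points gives $\EE e^{U(R)/(C\sigma_0)}\leq R^{Cd}$, and Jensen's inequality concludes. Let $R<t^{0.1}$, so that the box has width $O(t^{0.9})$.

Let $l_i=2^{-i}t$, $\sigma_i=2^{-i\alpha}\sigma_0$ and $w_i=\sqrt{l_i\sigma_i/m}$, for those $i\geq0$ with $l_i\geq t^{0.95}$. Let $\mathcal N_i$ be the set of points of the dilated box $100\mathcal B(R)$ whose first coordinate is in $l_i\ZZ$ and whose other coordinates are in a cubic lattice of covering radius $w_i$. Let $U_i$ be the maximum of $|D|$ over pairs in $\mathcal N_i\cup\mathcal N_{i+1}$ at distance at most $40l_i$. By (\ref{hyp}),
\begin{equation}\label{net}
\EE e^{U_i/(C\sigma_i)}\leq(CdR2^i)^{5d}\;.
\end{equation}

Take $X,Y\in10\mathcal B(R)$ with first coordinates satisfying $Y_1-X_1\geq t^{0.98}$; closer pairs are covered by $U_*$. Choose $i_0$ with $8l_{i_0}\leq Y_1-X_1\leq32l_{i_0}$. For $i\geq i_0$, pick $X^i\in\mathcal N_i$ within $w_i$ of the segment $[X,Y]$, with first coordinate in $X_1+[l_i,2l_i)$. Pick $Y^i$ symmetrically. In the polygon $X,\dots,X^{i_0+1},X^{i_0},Y^{i_0},Y^{i_0+1},\dots,Y$, an edge of generation $i$ is longer than its projection on $[X,Y]$ by at most $Cw_i^2/l_i=C\sigma_i/m$. Hence
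$$D(X,Y)\leq\bar U:=2U_*+\sum_i(3U_i+C\sigma_i)\;.$$

For a lower bound when $X,Y\in\mathcal B(R)$, choose $i$ with $l_i\leq Y_1-X_1\leq4l_i$. Pick $X^-,Y^+\in\mathcal N_i$ within $w_i$ of the line $XY$, with first coordinates in $X_1-[l_i,2l_i)$ and $Y_1+[l_i,2l_i)$. They lie in $10\mathcal B(R)$, and
$$D(X,Y)\geq D(X^-,Y^+)-D(X^-,X)-D(Y,Y^+)-C\sigma_i\geq-4\bar U\;.$$
So $U(R)\leq4\bar U$. Now $\sum\sigma_i\leq2d\sigma_0$ and $\sum i\sigma_i\leq Cd^2\sigma_0$. Hölder's inequality and (\ref{net}) give $\EE e^{U(R)/(Cd\sigma_0)}\leq(2R)^{Cd^2}$, and Jensen's inequality concludes again.
\end{proof}

\subsection{The rescaled kernel}

Take $\cE=d^{40}\sigma_0$ as the unit of passage time and $w=\sqrt{t\cE/m}$ as the transverse unit. For $x,y\in\RR^d$, let $X=(0,wx)$, $Y=(t,wy)$ and $P=P_1$. Let $T^\flat(x,y)$ be defined like $T_P(X,Y)$, but with curves restricted to the tube of transverse radius $\eps w/2$ around $[X,Y]$. Define $\xi(x,y)$ by truncating
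$$\big(m|X-Y|-T^\flat(x,y)\big)/\cE$$
to $[-\eps,\eps]$, and multiplying by a continuous cutoff in $|x-y|$, equal to $1$ up to $10e^d$ and to $0$ beyond $20e^d$.

Call $(x,y)$ \emph{allowed} if $w|x-y|\leq t/4$ and $w|x|,w|y|\leq n_0t$. Let $U_P$ be the supremum of $(T_P-T)(X,Y)$ over allowed pairs. By (F2), $\|U_P\|=o(\sigma_0)$. Put $R_j=100\cdot2^je^dd^{20}$ and
$$\widehat U=\max\big\{U(R_j)+U_P-j\cE/2\;:\;j\geq0,\ 2^je^dw\leq n_0t\big\}\;.$$
Lemma \ref{unif} gives
\begin{equation}\label{hat}
\EE\exp\big(\widehat U/(2d^5\sigma_0)\big)\leq e^d\;.
\end{equation}
In particular, the event $\mathcal G=\{\widehat U\leq d^{27}\sigma_0\}$ fails with probability at most $\eta/4$.

Suppose that $\mathcal G$ holds and $|x|,|y|\leq2e^d$. A curve from $X$ to $Y$ which reaches the lateral boundary of the tube costs at least $m|X-Y|+\eps^2\cE/4-2\widehat U$. Since $\eps^2\cE=d^{30}\sigma_0$, neither the tube nor the truncation has any effect, and
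\begin{equation}\label{exact}
\cE\,\xi(x,y)=m|X-Y|-T_P(X,Y)\;.
\end{equation}

\begin{lemm}
For $t$ large, $\xi$ is admissible.
\end{lemm}
\begin{proof}
Affine maps which preserve the first coordinate carry tubes onto tubes, so $\xi$ is continuous. For (i), cut $P$ into boxes of bounded diameter. The sites are their rescaled centres, and the variable of a box $Q$ is the function $\zeta*(\II_Q\omega)$. Since $\zeta\geq0$, it is associated, by the Harris inequality for Poisson processes \cite[Theorem 20.4]{LP} or by Pitt's theorem for positively correlated Gaussian variables \cite{P}. Since $\varphi$ is monotone, $\xi$ is nondecreasing for the pointwise order or its reverse. Property (ii) is clear.

For (iii), we first show that on $\mathcal G$, for $|x|,|y|\leq2e^d$, moving $X$ and $Y$ by $O(\cE)$ changes $D(X,Y)$ by at most $4U_*+o(\cE)$. Take a curve from $X$ to $Y$ of cost at most $T(X,Y)+1$. It stays in $\mathcal B(R_0)$, by the computation made for the tube. Let $X''$ be a point of the curve at distance $t^{0.9}$ from $X$. Then
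$$|X-X''|+|X''-Y|-|X-Y|=O(\cE)=O(t^{0.6})\;,$$
so the angle between $X''-X$ and $Y-X$ is $o(1)$. If $|X'-X|=O(\cE)$, it follows that
\begin{align*}
T(X',Y)-T(X,Y)&\leq m(|X'-X''|-|X-X''|)+2U_*+1\\
&=m(|X'-Y|-|X-Y|)+2U_*+o(\cE)\;.
\end{align*}
The reverse inequality and the other endpoint are treated in the same way.

Now let $|b|\leq e^d$. Let $\Theta$ be the rotation, in the plane of $e_1$ and $(0,b)$, which takes $e_1$ to the direction of $(t,wb)$. Its angle is $O(w/t)$. For $|x|,|y|\leq e^d$, the points $\Theta(0,wx)$ and $\Theta(t,wy)$ are therefore within $O(w^2/t)=O(\cE)$ of $(0,wx)$ and $(t,w(y+b))$. Let $\tilde\xi$ be the kernel of the metric $T(\Theta\cdot,\Theta\cdot)$, which has the same law as $T$. If $\mathcal G$ holds for both metrics, (\ref{exact}) gives
$$|\xi(x,y+b)-\tilde\xi(x,y)|\leq(4U_*+U_P+\tilde U_P)/\cE+o(1)\;.$$
The right side tends to $0$ in probability, which proves (iii).
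\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Let $W_1$ be the supremum, over allowed pairs, of the positive part of
$$\big|m|X-Y|-T_P(X,Y)-\cE\xi(x,y)\big|-\cE\log_+\big(e^{-d}\max(|x|,|y|)\big)\;.$$
By (\ref{exact}) and the definition of $\widehat U$, we have $W_1\leq(\widehat U+\cE)\II_{\mathcal G^c}$. So (\ref{hat}) gives $\EE e^{W_1/\cE}\leq1+\eta$. Define $\xi_i$ and $W_i$ in the same way in $P_i$. They depend only on the noise in $P_i$, so they are independent for different $i$. Hence $W=\sum_{i\leq n_0}W_i$ satisfies $\|W\|\leq\cE$.

Let $n\leq n_0$, and write a sequence of (F3) as $X_i=(it,w\gamma_i)$. If $\gamma$ stays in $B(e^d)$, then
$$m|X_i-X_{i-1}|=mt+\tfrac12\cE|\gamma_i-\gamma_{i-1}|^2+o(\cE)\;,$$
so the cost of the sequence is within $W+o(\cE)$ of $nmt-\cE S(\gamma)$. For any sequence, $m|X_i-X_{i-1}|\geq mt+\frac13\cE|\gamma_i-\gamma_{i-1}|^2$. If $R=\max|\gamma_i|>e^d$, the cost is therefore at least
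$$nmt+\cE\Big(\frac{R^2}{3n}-n\eps-n\log R\Big)-W\geq nmt-\cE G_n-W\;.$$
Consequently $|\widehat T_n-nmt+\cE G_n|\leq W+o(\cE)$. By Theorem \ref{dir} and (F3),
$$\|T_{nt}-m'nt\|\leq2d^6\cE\quad\text{for all }n\leq n_0\;,\qquad\text{where }m'=m-\cE\psi_0/t\;.$$
For $nt\leq u\leq(n+1)t$, the triangle inequality bounds $T_u$ above by $T_{nt}+T(nte_1,ue_1)$ and below by $T_{(n+1)t}-T(ue_1,(n+1)te_1)$. With (\ref{hyp}), this gives $\sigma(n_0t)\leq d^{47}\sigma_0$. Since $n_0^\alpha\geq d^{49}$, the implication (\ref{step}) is proved.

As $0\leq T_u\leq u\sup\varphi$, we can choose $A$ so that $\sigma(u)\leq Au^\alpha$ holds from $u=1$ up to $n_0$ times the threshold in (\ref{step}). It then holds for all $u\geq1$. So (\ref{hyp}) is valid for every large $t$. Letting $t\to\infty$ there gives $\|T(0,v)-\mu|v|\|\leq CA(1+|v|)^\alpha$, and the theorem follows from Markov's inequality. \qed

\begin{rem}
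{\rm Lemma \ref{unif} now holds for all large $t$, with $w_0$ of order $t^{(1+\alpha)/2}$. For fixed $R$, a geodesic from $0$ to $te_1$ can leave $\mathcal B(R)$ only if $U(R)\geq cR^2\sigma_0$. So the wandering exponent is at most $\frac12+d^{-1+o(1)}$.}
\end{rem}

\begin{rem}
{\rm We have proved only an upper bound on $\chi(d)$, and it is informative only for large $d$. The argument does not cover the lattice $\ZZ^{d+1}$, where we know no substitute for the rotations that give property (iii).}
\end{rem}

\end{document}
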